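\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\en}{en}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\poly}{poly}

\title{Vertex Sparsifiers for Graph Cuts and Hypergraph Energies\\ Need Superpolynomial Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
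\maketitle

\begin{abstract}
Graphs and hypergraphs can be sparsified to a nearly linear number of edges.
Vertex sparsification asks for more: given $k$ terminals, find a network whose size depends only on $k$ and the error $\epsilon$, and which behaves like the original at the terminals.
For the energy of an ordinary graph this is achieved by Gaussian elimination.
For minimum cuts in ordinary graphs, and for the energy of hypergraphs, it has been open whether size $\poly(k/\epsilon)$ is possible.

We show that it is impossible in both cases.
For $k^{-1/2}\le\epsilon\le c$, where $c>0$ is an absolute constant, preserving the terminal cuts of an undirected graph within $1\pm\epsilon$ requires $(2\epsilon^2k)^{\Omega(1/\epsilon^2)}$ vertices.
The size is therefore superpolynomial for every $\epsilon=o(1)$, and exponential at $\epsilon=1/\sqrt k$.
For hypergraph energies we prove the bound $(2\epsilon k)^{\Omega(1/\epsilon)}$.
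Both bounds allow arbitrary Steiner vertices, and they also hold for the number of bits in any randomized data structure.

The proof has two ingredients.
The first is that the dual graph of an arrangement of nearly orthogonal hyperplanes stores one bit per hyperplane, and a minimum cut reads this bit.
The second is a way to query such an arrangement in about $\epsilon^{-2}\log k$ dimensions through only $k$ terminals.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

We study whether sparsification can remove vertices as well as edges.
The \emph{energy} of a vector $y\in\R^V$ in a weighted hypergraph $H=(V,E,w)$ is
\[
 Q_H(y):=\sum_{e\in E}w(e)\cdot\max_{u,v\in e}(y_u-y_v)^2 .
\]
For $X\subseteq V$, the value $Q_H(\one_X)$ is the weight of the hyperedges cut by $X$.
Kapralov, Krauthgamer, Tardos and Yoshida~\cite{KKTY21b} proved that all energies of an $n$-vertex hypergraph are preserved within $1\pm\epsilon$ by $O(n\epsilon^{-4}\log^3n)$ reweighted hyperedges.
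This was improved in~\cite{Lee23,JLS23}, and most recently to $O(n\epsilon^{-2}\log n)$~\cite{LZ26}.
The number of hyperedges is thus no longer an obstacle, and what remains is the number of vertices.

Often only a small set $K\subseteq V$ of $k$ \emph{terminals} is visible.
They may be the labeled points of a learning problem, or the boundary of one piece in a divide-and-conquer algorithm.
The other vertices, called \emph{Steiner vertices}, take whichever values are best.
For $S\subseteq K$ and $x\in\R^K$, the relevant quantities are then
\[
 \cut_H(S):=\min_{X\subseteq V:\ X\cap K=S}Q_H(\one_X)
 \qquad\text{and}\qquad
 Q_{H,K}(x):=\min_{y\in\R^V:\ y|_K=x}Q_H(y).
\]
Let $\wt H$ be any weighted graph or hypergraph whose vertex set contains $K$.
We call it an \emph{$\epsilon$-cut vertex sparsifier} of $H$ if $\cut_{\wt H}(S)\in(1\pm\epsilon)\cut_H(S)$ for all $S$, and an \emph{$\epsilon$-spectral vertex sparsifier} if $Q_{\wt H,K}(x)\in(1\pm\epsilon)Q_{H,K}(x)$ for all $x$.
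It may have Steiner vertices of its own, unrelated to those of $H$.

One case is completely understood.
If $H$ is an ordinary graph, then $Q_{H,K}$ is the quadratic form of a Schur complement of its Laplacian.
This is again a Laplacian, so $k$ vertices and $O(k/\epsilon^2)$ edges suffice~\cite{BSS12}.
For hypergraph energies no analogue is known.
Even for cuts in ordinary graphs, the best general upper bounds are those for exact sparsifiers, which are doubly exponential in $k$~\cite{HKNR98,KR14}.
Size $\poly(k/\epsilon)$ has been achieved for special classes, namely quasi-bipartite graphs~\cite{AGK14,JLLS23} and planar graphs~\cite{CT25}.
Whether it can be achieved for all graphs is a basic question of the area that began with~\cite{Moi09,LM10}.
To our knowledge, the known superpolynomial lower bounds either require essentially exact answers or restrict how the sparsifier is built.

We answer this question in the negative.
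The obstruction is information-theoretic.
An \emph{$\epsilon$-cut sketch} is a randomized data structure, built from $(H,K)$, that answers each query $S$ with a value in $(1\pm\epsilon)\cut_H(S)$ with probability at least $2/3$.
An \emph{$\epsilon$-spectral sketch} does the same for $Q_{H,K}(x)$.

\begin{theorem}\label{thm:cut}
There is an absolute constant $c>0$ such that the following hold whenever $k^{-1/2}\le\epsilon\le c$.
Every $\epsilon$-cut sketch for undirected graphs with $k$ terminals needs at least
\[
 (2\epsilon^2k)^{c/\epsilon^2}
\]
bits in the worst case.
Moreover, there is an undirected graph with $k$ terminals all of whose $\epsilon$-cut vertex sparsifiers have at least this many vertices.
\end{theorem}

\begin{theorem}\label{thm:spectral}
There is an absolute constant $c>0$ such that the following hold whenever $1/k\le\epsilon\le c$.
Every $\epsilon$-spectral sketch for hypergraphs with $k$ terminals needs at least
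\[
 (2\epsilon k)^{c/\epsilon}
\]
bits in the worst case.
Moreover, there is a hypergraph with $k$ terminals all of whose $\epsilon$-spectral vertex sparsifiers have at least this many vertices.
\end{theorem}

These theorems rule out size $\poly(k/\epsilon)$, and also size $f(\epsilon)\cdot k^{O(1)}$ for any function $f$.
At $\epsilon=1/\sqrt k$, Theorem~\ref{thm:cut} gives $2^{\Omega(k)}$ bits.
Up to the constant in the exponent, nothing then improves on a table of all $2^k$ answers.
A flow sparsifier is a cut sparsifier of the same quality, so Theorem~\ref{thm:cut} applies to flow sparsifiers too.
Theorem~\ref{thm:spectral} separates hypergraphs from graphs: they behave almost identically under edge sparsification, but very differently under vertex elimination.

For a \emph{fixed} $\epsilon$ our bounds are polynomial in $k$, with a degree that tends to infinity as $\epsilon\to0$.
We do not decide whether size $k^{f(\epsilon)}$ is achievable, or whether polynomial size is achievable for some large constant approximation factor.
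The hypergraphs in Theorem~\ref{thm:spectral} have large rank.

\subsection{Additional Related Work}

Exact cut vertex sparsifiers, or mimicking networks, were introduced by Hagerup, Katajainen, Nishimura and Ragde~\cite{HKNR98}.
Krauthgamer and Rika~\cite{KR13} and Khan and Raghavendra~\cite{KR14} proved that they need size $2^{\Omega(k)}$, and~\cite{KR13} also treats exact data structures.
Theorem~\ref{thm:cut} shows that the exponential bound survives an error of $1/\sqrt k$.
When the capacities are integers and the terminals have total degree $C$, the size can be made polynomial in $C$~\cite{Chu12,KW20}; here $C$ need not be bounded in terms of $k$.
Without Steiner vertices, the best possible approximation factor is polylogarithmic in $k$~\cite{Moi09,LM10,MM16}.

The closest earlier lower bounds are due to Chen and Tan~\cite{CT24,CT25}.
They concern sparsifiers obtained by contracting sets of vertices.
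In particular,~\cite{CT25} shows that such $\epsilon$-cut sparsifiers may need $k^{\wt\Omega(1/\epsilon)}$ vertices.
The hard graphs there are quasi-bipartite, so they do have unrestricted sparsifiers of size $\poly(k/\epsilon)$.
For unrestricted sketches, the bounds we know of come from instances without Steiner vertices, and these are polynomial~\cite{ACKQWZ16,CKST19,KKTY21a,CGKPTT26}.

Our construction borrows three ideas.
It is known in homogenization theory that thin planar layers of cheap material lower the surface tension in chosen directions; see, e.g.,~\cite{BK18}.
Treating surfaces in a cell complex as cuts in its dual graph, certified by flows, goes back at least to Sullivan~\cite{Sul90}.
Finally, nearly orthogonal directions are the basis of the Ruzsa--Szemer\'edi graphs of Fischer et al.~\cite{FLNRRS02}, which~\cite{KKTY21a} used to store bits in hypergraph cuts.

\section{Preliminaries}\label{sec:prelims}

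Weights are nonnegative reals, and an ordinary graph is a hypergraph whose hyperedges have size two.
We write $\osc_e(y):=\max_{v\in e}y_v-\min_{v\in e}y_v$.
For $T>0$, let $\clip_T(a):=\max(-T,\min(T,a))$.

\subsection{Terminal Cuts and Energies}

We query energies only at indicator vectors, so we put $\en_H(S):=Q_{H,K}(\one_S)$.
The symbol $\val$ stands for either $\cut$ or $\en$.
Truncating potentials to $[0,1]$ increases no oscillation, which gives the following.

\begin{fact}\label{fact:range}
The minimum defining $\en_H(S)$ is attained by a vector in $[0,1]^V$.
\end{fact}

We use edge sparsification once, to turn a vertex sparsifier into a short string.
Any polynomial bound, such as that of~\cite{KKTY21b}, would serve.

\begin{theorem}[\cite{Lee23,JLS23}]\label{thm:edge}
Let $H$ be a weighted hypergraph on $N$ vertices and let $0<\epsilon<1$.
There is a weighted hypergraph $H_1$ on the same vertices, with $O(\epsilon^{-2}N\log^2N)$ hyperedges, such that $Q_{H_1}(y)\in(1\pm\epsilon)Q_H(y)$ for all $y$.
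\end{theorem}

\subsection{The Laplace Distribution}

Throughout, $z\in\R^D$ is a random point with density
\[
 \rho(z):=2^{-D}e^{-\|z\|_1}.
\]
Its vector of signs $\sgn z$ is uniform in $\{\pm1\}^D$.
For $\theta\in\{\pm1\}^D$ we define
\[
 \hat\theta:=\theta/\sqrt D,\qquad
 \ell_\theta(z):=\langle z,\hat\theta\rangle,\qquad
 s_\theta(z):=\langle\sgn z,\hat\theta\rangle .
\]
Integrals over subsets of a hyperplane are taken with respect to $(D-1)$-dimensional volume.

\begin{fact}\label{fact:laplace}
For every $\theta\in\{\pm1\}^D$:
\begin{enumerate}
\item $\E s_\theta=0$, $\E[s_\theta\ell_\theta]=1$ and $\E\ell_\theta^2=2$.
\item The derivative of $\rho$ in direction $\hat\theta$ is $-s_\theta\rho$ almost everywhere.
\item $p_\theta:=\int_{\theta^\perp}\rho\ge1/5$.
\end{enumerate}
\end{fact}

\begin{proof}
The coordinates of $z$ are independent and symmetric, with $\E|z_i|=1$ and $\E z_i^2=2$.
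This gives the first item, and the second follows by differentiation.
The density of $\ell_\theta(z)$ is even and log-concave, so its maximum is its value $p_\theta$ at $0$.
A density bounded by $p$ has variance at least $1/(12p^2)$.
Hence $p_\theta\ge1/\sqrt{24}>1/5$.
\end{proof}

\subsection{Codes and Stored Bits}

\begin{fact}\label{fact:code}
There is a set $\C\subseteq\{\pm1\}^D$ with $|\C|\ge e^{D/8}/2$ such that $|\langle\hat\theta,\hat\theta'\rangle|\le1/2$ for all distinct $\theta,\theta'\in\C$.
\end{fact}

\begin{proof}
Choose vectors greedily.
By Hoeffding's inequality, each choice excludes at most a $2e^{-D/8}$ fraction of the cube.
\end{proof}

We fix such a set $\C$ in every dimension.
Our hard instances are indexed by the subsets of $\C$.

\begin{definition}\label{def:gap}
Let $(H_U)_{U\subseteq\C}$ be hypergraphs with a common terminal set $K$, and let $S_\theta\subseteq K$ for $\theta\in\C$.
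The family has \emph{gap $g$ for $\val$} if there are intervals $I_0,I_1\subseteq(-\infty,1/2]$, at distance at least $g$ from each other, such that for all $U$ and $\theta$,
\[
 \val_{H_U}(S_\theta)\in I_1\ \text{ if }\theta\in U,
 \qquad
 \val_{H_U}(S_\theta)\in I_0\ \text{ if }\theta\notin U.
\]
\end{definition}

\begin{lemma}\label{lem:index}
Suppose that a family has gap $g$ for $\val$.
Consider a randomized data structure that, for every $U$ and $\theta$, estimates $\val_{H_U}(S_\theta)$ with additive error less than $g/2$, with probability at least $2/3$.
It needs at least $e^{D/8}/26$ bits.
\end{lemma}

\begin{proof}
This is the standard bound for the Index problem.
Choose $U$ uniformly at random and condition on the shared random coins.
The $|\C|$ events $\theta\in U$ are independent fair bits, and each can be guessed from the data structure with overall probability at least $2/3$.
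By Fano's inequality, the data structure has at least $(1-H_2(1/3))|\C|\ge|\C|/13$ bits, where $H_2$ is the binary entropy.
\end{proof}

\section{Technical Overview}

\subsection{Storing Bits in an Ordinary Graph}

Suppose that the Steiner vertices are independent, each joined only to terminals.
Then $\cut_H$ is a sum of simple terms, and sampling reduces it to polynomial size.
A hard graph must therefore have Steiner vertices that interact.

We take them to be the cells into which $\R^D$ is divided by the hyperplanes $\theta^\perp$, for $\theta\in U$.
Two adjacent cells are joined by an edge whose capacity is proportional to the area of their common facet, measured with the density $\rho$.
A set of cells is a region, and its cut is the perimeter of that region.
The terminals act as an external field.
On query $\theta$, they reward a region $\Omega$ by an amount proportional to $\int_\Omega s_\theta\rho$.

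By the divergence theorem, this reward is the flux of the vector field $\rho\hat\theta$ through the boundary of $\Omega$.
If $\theta\in U$, then the halfspace $\{\ell_\theta>0\}$ is a union of cells, and the field crosses its boundary at a right angle.
The flux equals the perimeter.
If $\theta\notin U$, then the field crosses \emph{every} facet obliquely, and the flux is at most half the perimeter.
With the right price for perimeter, a profitable region exists exactly when $\theta\in U$.
This holds however many hyperplanes there are, so the graph stores $2^{\Omega(D)}$ bits.

\subsection{Many Dimensions from Few Terminals}

The simplest way to create the field uses two terminals for each coordinate.
Each point $z$ is then tied to $D$ terminals, which pull it toward both sides of the cut.
Their net pull is a $1/\sqrt D$ fraction of the total, and the rest adds a fixed amount to the cut.
An error $\epsilon$ therefore permits $D\approx\epsilon^{-2}$.
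This is done in Section~\ref{sec:warmup}.

To gain a factor of $\log k$, we split the coordinates into $b$ blocks of length $d$.
Each sign pattern on a block gets its own group of terminals.
The query is free to place these terminals as it likes, and it uses them to announce the inner product of that pattern with the corresponding block of $\theta$.
Cancellation inside a block now costs nothing.
The net pull is about $1/\sqrt b$, while the dimension is $bd$ and the number of terminals is $b\cdot2^{O(d)}$.
Taking $b\approx\epsilon^{-2}$ and $d\approx\log(\epsilon^2k)$ gives Theorem~\ref{thm:cut}.
The details are in Section~\ref{sec:interface}.

\subsection{Extension to Hypergraph Energies}

For energies, the Steiner vertices form a fine grid.
At each grid point we place one hyperedge, which contains a small step in each direction $\pm\theta$ with $\theta\in U$.
Its energy measures the steepest slope of the potential among these directions.
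Following the field $s_\theta$ is thus expensive when $\theta\in U$, and cheap otherwise.
The gain is quadratic in the net pull, so we can afford only $b\approx1/\epsilon$ blocks.
This is carried out in Section~\ref{sec:energy}.
Section~\ref{sec:final} converts the bounds on bits into bounds on vertices.

\section{Warm-Up: An Exponential Lower Bound}\label{sec:warmup}

We first prove a special case, which already rules out sketches of size $\poly(k/\epsilon)$.

\begin{theorem}\label{thm:warmup}
Let $k$ be even and $\epsilon\le1/(11\sqrt k)$.
Every $\epsilon$-cut sketch for undirected graphs with $k$ terminals needs at least $e^{k/16}/26$ bits.
\end{theorem}

The next definition records what we need from the terminals.
We fix $\eta:=1/50$.

\begin{definition}\label{def:interface}
An \emph{interface} of dimension $D$ and strength $\lambda>0$ consists of a finite set $K$, subsets $K(z)\subseteq K$ of a common size $J$ that depend only on $\sgn z$, and subsets $S_\theta\subseteq K$ for $\theta\in\{\pm1\}^D$.
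We require that for every $\theta$,
\begin{equation}\label{eq:interface}
 \frac{|K(z)\cap S_\theta|}{J}=\frac12+\lambda\bigl(s_\theta(z)+\xi_\theta(z)\bigr),
 \qquad\text{where}\quad \E\xi_\theta=0\quad\text{and}\quad\E\xi_\theta^2\le\eta^2 .
\end{equation}
\end{definition}

The following lemma is the core of the paper.
We prove it in Section~\ref{sec:arrangement}.

\begin{lemma}\label{lem:arrangement}
For every interface of strength $\lambda$, there is a family of undirected graphs $(G_U)_{U\subseteq\C}$ with terminal set $K$ that has gap $\lambda/7$ for $\cut$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:warmup}]
Let $D:=k/2$ and $K:=[D]\times\{\pm1\}$.
Put $K(z):=\{(i,\sgn z_i):i\in[D]\}$ and $S_\theta:=\{(i,\theta_i):i\in[D]\}$.
Then
\[
 \frac{|K(z)\cap S_\theta|}{D}=\frac12+\frac{\langle\sgn z,\theta\rangle}{2D}=\frac12+\frac{s_\theta(z)}{2\sqrt D}.
\]
This is an interface of strength $1/(2\sqrt D)$, with $\xi_\theta=0$.
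Lemma~\ref{lem:arrangement} gives a family with gap $g=1/(14\sqrt D)>\epsilon$.
The queried values are at most $1/2$, so the additive error of the sketch is at most $\epsilon/2<g/2$.
Now apply Lemma~\ref{lem:index}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:arrangement}}\label{sec:arrangement}

Fix $U\subseteq\C$.
The hyperplanes $\theta^\perp$, for $\theta\in U$, are distinct.
They divide $\R^D$ into finitely many open polyhedral cones, which we call \emph{cells}.
Each $(D-1)$-dimensional face of the arrangement, or \emph{facet}, lies in exactly one of the hyperplanes and separates exactly two cells.
The vertices of $G_U$ are the terminals and the cells.
There are two kinds of edges.
\begin{itemize}
\item For each facet $F$, the two cells that it separates are joined with weight $\lambda\int_F\rho$.
\item A cell $C$ and a terminal $v$ are joined with weight $\frac1J\Pr[z\in C\text{ and }v\in K(z)]$.
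\end{itemize}

Let $X$ be a set of cells, and let $\Omega$ be their union.
Write $\partial X$ for the set of facets with exactly one of their two cells in $X$, and put $\Per(X):=\sum_{F\in\partial X}\int_F\rho$.

\begin{claim}\label{cl:cost}
For every $\theta\in\C$, the weight of the edges of $G_U$ cut by $S_\theta\cup X$ is
\[
 \frac12+\lambda\Bigl(\Per(X)-2\int_\Omega s_\theta\rho+\delta\Bigr)
 \qquad\text{for some }|\delta|\le\eta.
\]
If $X$ is empty, the weight is exactly $1/2$.
\end{claim}

\begin{proof}
The edges between cells contribute $\lambda\Per(X)$.
Let $h:=\lambda(s_\theta+\xi_\theta)$, and note that $\E h=0$.
A point $z\in\Omega$ pays for the terminals of $K(z)$ outside $S_\theta$, and a point $z\notin\Omega$ pays for those inside $S_\theta$.
By~\eqref{eq:interface}, the edges at the terminals contribute
\[
 \int_\Omega\Bigl(\frac12-h\Bigr)\rho+\int_{\R^D\setminus\Omega}\Bigl(\frac12+h\Bigr)\rho
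 =\frac12-2\int_\Omega h\rho .
\]
So the formula holds with $\delta=-2\int_\Omega\xi_\theta\rho$.
Since $\xi_\theta$ has mean zero, $|\delta|\le\E|\xi_\theta|\le\eta$.
\end{proof}

\begin{claim}\label{cl:flux}
For $F\in\partial X$, let $n_F$ be the unit normal to $F$ that points out of $\Omega$.
Then
\[
 \int_\Omega s_\theta\rho=-\sum_{F\in\partial X}\langle n_F,\hat\theta\rangle\int_F\rho .
\]
\end{claim}

\begin{proof}
The vector field $\rho\hat\theta$ is Lipschitz and decays exponentially.
By Fact~\ref{fact:laplace}, its divergence is $-s_\theta\rho$.
Apply the divergence theorem to each cell of $X$ and add the results.
A facet with both of its cells in $X$ appears twice, with opposite normals, and cancels.
\end{proof}

Taking $X$ empty shows that $\cut_{G_U}(S_\theta)\le1/2$ for every $\theta$.
We now treat the two cases.

\paragraph{Directions outside $U$.}
Let $\theta\in\C\setminus U$.
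Every normal $n_F$ equals $\pm\hat\theta'$ for some $\theta'\in U$, so $|\langle n_F,\hat\theta\rangle|\le1/2$.
Claim~\ref{cl:flux} gives $2\int_\Omega s_\theta\rho\le\Per(X)$ for every set $X$ of cells.
By Claim~\ref{cl:cost},
\begin{equation}\label{eq:out}
 \cut_{G_U}(S_\theta)\ge\frac12-\lambda\eta=\frac12-\frac{\lambda}{50}.
\end{equation}

\paragraph{Directions in $U$.}
Let $\theta\in U$, and let $X$ consist of the cells on which $\ell_\theta>0$.
The facets in $\partial X$ tile $\theta^\perp$, and each has $n_F=-\hat\theta$.
Hence $\Per(X)=p_\theta$, and Claim~\ref{cl:flux} gives $\int_\Omega s_\theta\rho=p_\theta$.
By Claim~\ref{cl:cost} and Fact~\ref{fact:laplace},
\begin{equation}\label{eq:in}
 \cut_{G_U}(S_\theta)\le\frac12-\lambda(p_\theta-\eta)\le\frac12-\frac{9\lambda}{50}.
\end{equation}

The bounds~\eqref{eq:out} and~\eqref{eq:in} differ by $8\lambda/50>\lambda/7$, which proves the lemma.\qed

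\section{Interfaces of High Dimension}\label{sec:interface}

The interface of the warm-up has strength about $1/\sqrt D$.
We now show that additional terminals raise the dimension without lowering the strength.

\begin{lemma}\label{lem:interface}
For all positive integers $b$ and $d$, there is an interface of dimension $D=bd$ and strength $\lambda\ge1/(52\sqrt b)$ with at most $52b\cdot4^d$ terminals.
\end{lemma}

\begin{proof}
Split the coordinates into $b$ blocks of length $d$, and write $z^{(i)}$ and $\theta^{(i)}$ for the $i$th blocks of $z$ and $\theta$.
Let $T:=\lceil25\sqrt d\,\rceil\le26\sqrt d$ and $L:=\{-T+1,\dots,T\}$.
Define
\begin{align*}
 K&:=[b]\times\{\pm1\}^d\times L,\\
 K(z)&:=\{(i,\sgn z^{(i)},j):i\in[b],\ j\in L\},\\
 S_\theta&:=\{(i,\sigma,j)\in K:\langle\sigma,\theta^{(i)}\rangle\ge j\}.
\end{align*}
Then $J=2Tb$ and $|K|=2Tb\cdot2^d\le52b\cdot4^d$.

Fix $\theta$, and put $A_i:=\langle\sgn z^{(i)},\theta^{(i)}\rangle$.
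These variables are independent, each is a sum of $d$ independent signs, and $\sum_iA_i=\sqrt D\,s_\theta(z)$.
For an integer $a$, exactly $T+\clip_T(a)$ elements of $L$ are at most $a$.
Therefore
\[
 \frac{|K(z)\cap S_\theta|}{J}
 =\frac12+\frac1{2Tb}\sum_{i=1}^b\clip_T(A_i)
 =\frac12+\lambda\bigl(s_\theta(z)+\xi_\theta(z)\bigr),
\]
where
\[
 \lambda:=\frac{\sqrt D}{2Tb}\ge\frac1{52\sqrt b}
 \qquad\text{and}\qquad
 \xi_\theta:=\frac1{\sqrt D}\sum_{i=1}^b\bigl(\clip_T(A_i)-A_i\bigr).
\]

The terms of $\xi_\theta$ are independent, and they have mean zero by symmetry.
Every real $a$ satisfies $|\clip_T(a)-a|=\max(|a|-T,0)\le a^2/(4T)$.
Since $\E A_i^4\le3d^2$, we obtain
\[
 \E\xi_\theta^2\le\frac bD\cdot\frac{3d^2}{16T^2}=\frac{3d}{16T^2}\le\frac3{10000}<\eta^2 .\qedhere
\]
\end{proof}

\section{Hypergraph Energies}\label{sec:energy}

In this section we prove the counterpart of Lemma~\ref{lem:arrangement} for energies.

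\begin{lemma}\label{lem:energy}
For every interface of strength $\lambda$, there is a family of hypergraphs $(H_U)_{U\subseteq\C}$ with terminal set $K$ that has gap $\lambda^2/10$ for $\en$.
\end{lemma}

\begin{proof}
Let $\gamma$ be the reciprocal of a large integer.
The interface is fixed, and $o(1)$ denotes a quantity that tends to $0$ with $\gamma$, uniformly in all other choices.
Round $z$ to a finite grid by setting
\[
 \pi(z)_i:=\clip_{1/\gamma}\bigl(\gamma\lfloor z_i/\gamma\rfloor\bigr).
\]
For every $\theta\in\{\pm1\}^D$ and every $z$,
\begin{equation}\label{eq:grid}
 \|\pi(z+\gamma\theta)-\pi(z)\|_\infty\le\gamma,
 \qquad\text{and}\qquad
 \pi(z+\gamma\theta)=\pi(z)+\gamma\theta\ \text{ if }\|z\|_\infty\le1/\gamma-2\gamma .
\end{equation}
Fix $U\subseteq\C$, and define
\[
 e(z):=\{\pi(z)\}\cup\{\pi(z+\gamma\theta),\ \pi(z-\gamma\theta):\theta\in U\}.
\]
The vertices of $H_U$ are the terminals and the points in the image of $\pi$.
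There are two kinds of hyperedges.
\begin{itemize}
\item Each set $e$ of grid points is a hyperedge of weight $\frac2{\gamma^2D}\Pr[e(z)=e]$.
\item A grid point $u$ and a terminal $v$ are joined with weight $\frac1J\Pr[\pi(z)=u\text{ and }v\in K(z)]$.
\end{itemize}

Fix $\theta\in\C$.
Give the terminals the potentials $\one_{S_\theta}$, and give each grid point $u$ the potential $1/2+\phi(u)$.
Put
\[
 \Phi:=\phi\circ\pi
 \qquad\text{and}\qquad
 \Gamma:=\frac{\E[\osc_{e(z)}(\phi)^2]}{4\gamma^2D}.
\]
The hyperedges of the first kind contribute $8\Gamma$.
By~\eqref{eq:interface}, the average of $(\one_{S_\theta}(v)-1/2-\Phi(z))^2$ over $v\in K(z)$ equals $1/4-2\lambda(s_\theta+\xi_\theta)\Phi+\Phi^2$.
The total energy is therefore $1/4-\Delta(\phi)$, where
\begin{equation}\label{eq:gain}
 \Delta(\phi):=2\lambda\,\E[(s_\theta+\xi_\theta)\Phi]-\E\Phi^2-8\Gamma .
\end{equation}
Taking $\phi=0$ shows that $\en_{H_U}(S_\theta)\le1/4$.

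\paragraph{Directions in $U$.}
Let $\theta\in U$.
By Fact~\ref{fact:range} we may assume $|\phi|\le1/2$.
By Fact~\ref{fact:laplace} and dominated convergence,
\[
 \frac{\rho(z-\gamma\theta)-\rho(z+\gamma\theta)}{2\gamma\sqrt D}\longrightarrow s_\theta(z)\rho(z)
 \qquad\text{in }L^1(\R^D)\text{ as }\gamma\to0 .
\]
Integrate against the bounded function $\Phi$ and change variables.
Both $\pi(z+\gamma\theta)$ and $\pi(z-\gamma\theta)$ belong to $e(z)$, so
\[
 \E[s_\theta\Phi]
 =\frac{\E[\Phi(z+\gamma\theta)-\Phi(z-\gamma\theta)]}{2\gamma\sqrt D}+o(1)
 \le\sqrt\Gamma+o(1).
\]
Also $\E[\xi_\theta\Phi]\le\eta\sqrt{\E\Phi^2}$.
Substituting into~\eqref{eq:gain} and completing the squares,
\begin{equation}\label{eq:en-in}
 \Delta(\phi)\le\bigl(2\lambda\sqrt\Gamma-8\Gamma\bigr)+\bigl(2\lambda\eta\sqrt{\E\Phi^2}-\E\Phi^2\bigr)+o(1)
 \le\lambda^2\Bigl(\frac18+\eta^2\Bigr)+o(1).
\end{equation}

\paragraph{Directions outside $U$.}
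Let $\theta\in\C\setminus U$.
Choose $\phi(u):=\mu\ell_\theta(u)$ with $\mu:=\lambda/4$.
Every $\theta'\in U$ has $|\langle\theta',\hat\theta\rangle|\le\sqrt D/2$.
By~\eqref{eq:grid}, we thus have $\osc_{e(z)}(\phi)\le\mu\gamma\sqrt D$ with probability $1-o(1)$, and $\osc_{e(z)}(\phi)\le2\mu\gamma\sqrt D$ always.
Hence $\Gamma\le\mu^2/4+o(1)$.

As $\gamma\to0$, the function $\Phi$ converges to $\mu\ell_\theta$ in $L^2(\rho)$.
Fact~\ref{fact:laplace} and the Cauchy--Schwarz inequality now give
\begin{equation}\label{eq:en-out}
 \Delta(\phi)\ge2\lambda\mu\bigl(1-\sqrt2\,\eta\bigr)-2\mu^2-2\mu^2-o(1)
 =\lambda^2\Bigl(\frac14-\frac\eta{\sqrt2}\Bigr)-o(1).
\end{equation}

\paragraph{Choosing the grid.}
We have $1/8+\eta^2<0.13$ and $1/4-\eta/\sqrt2>0.23$.
For small enough $\gamma$, the bounds~\eqref{eq:en-in} and~\eqref{eq:en-out} show that $\en_{H_U}(S_\theta)\ge1/4-0.13\lambda^2$ when $\theta\in U$, and $\en_{H_U}(S_\theta)\le1/4-0.23\lambda^2$ when $\theta\notin U$.
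\end{proof}

\section{From Sketches to Sparsifiers}\label{sec:final}

A vertex sparsifier may have exponentially many hyperedges and arbitrary real weights, so it is not yet a short string.
We first deal with this point, and then set the parameters.

\subsection{Encoding a Vertex Sparsifier}

\begin{lemma}\label{lem:encode}
Let $1/N\le\epsilon\le1/2$, and let $\wt H$ be a weighted hypergraph on at most $N$ vertices with terminal set $K$.
There is a string of $N^{O(1)}$ bits from which $\val_{\wt H}(S)$ can be recovered with additive error at most $6\epsilon$, for every $S\subseteq K$ with $\val_{\wt H}(S)\le1$.
\end{lemma}

\begin{proof}
Theorem~\ref{thm:edge} gives a hypergraph $H_1$ with at most $M=N^{O(1)}$ hyperedges.
Fix $S$ as in the statement.
Its value in $H_1$ differs from its value in $\wt H$ by at most $\epsilon$, and in particular is at most $2$.

Obtain $H_2$ by lowering every weight above $B:=8M^2/\epsilon^2$ to $B$, and call the affected hyperedges \emph{heavy}.
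Clearly $\val_{H_2}(S)\le\val_{H_1}(S)\le2$.
A minimum cut of $H_2$ cuts no heavy hyperedge, so $\cut_{H_2}(S)=\cut_{H_1}(S)$.

For energies, let $y$ be an optimal vector for $H_2$ with entries in $[0,1]$.
Each heavy hyperedge has $\osc_e(y)\le\sqrt{2/B}$.
Let $Z$ be the union of the intervals $[\min_{v\in e}y_v,\max_{v\in e}y_v]$ over the heavy hyperedges.
Its length satisfies $|Z|\le M\sqrt{2/B}=\epsilon/2$.
The map
\[
 \psi(a):=\frac{|[0,a]\setminus Z|}{1-|Z|}
\]
fixes $0$ and $1$, is constant on each of these intervals, and has Lipschitz constant at most $(1-\epsilon/2)^{-1}$.
Applying it to the entries of $y$ keeps the terminal values and gives each heavy hyperedge oscillation zero.
Hence
\[
 \en_{H_1}(S)\le(1-\epsilon/2)^{-2}\en_{H_2}(S)\le(1+2\epsilon)\en_{H_2}(S)\le\en_{H_2}(S)+4\epsilon .
\]

Finally, round each weight of $H_2$ down to a multiple of $\epsilon/M$.
This changes the energy of any vector with entries in $[0,1]$ by at most $\epsilon$.
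The resulting hypergraph is described by $M(N+O(\log N))$ bits, and the three errors sum to at most $6\epsilon$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:cut} and~\ref{thm:spectral}}

We prove the two theorems together.
Put $q:=2$ for cuts and $q:=1$ for energies, so that the hypothesis reads $\epsilon^qk\ge1$ and $\epsilon\le c$.
By Lemmas~\ref{lem:arrangement}, \ref{lem:interface} and~\ref{lem:energy}, for all $b,d\ge1$ there is a family in dimension $D=bd$, with at most $52b\cdot4^d$ terminals, whose gap satisfies
\[
 g\ge c_1b^{-1/q},\qquad\text{where }c_1:=\frac1{10\cdot52^2}.
\]
For cuts, this family consists of ordinary undirected graphs.

\paragraph{Parameters.}
Let $c_0:=(c_1/15)^q$, and set
\[
 b:=\lfloor c_0\epsilon^{-q}\rfloor,
 \qquad
 d:=\Bigl\lfloor\log_4\frac k{52b}\Bigr\rfloor .
\]
If $c$ is small enough, then $b\ge c_0\epsilon^{-q}/2\ge1$.
The choice of $b$ ensures that $g\ge15\epsilon$.
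Since $c_0\le1/416$, we have $k/(52b)\ge8\epsilon^qk\ge8$.
Thus $d\ge1$ and $d\ge\log_4(2\epsilon^qk)$.
The family has at most $k$ terminals, and we add isolated terminals to reach exactly $k$.
Its dimension satisfies
\[
 D\ge\frac{c_0}{2\epsilon^q}\log_4(2\epsilon^qk).
\]
For small enough $c$, this is large enough that
\begin{equation}\label{eq:final}
 \frac{e^{D/8}}{26}\ge e^{D/16}\ge(2\epsilon^qk)^{c_2/\epsilon^q}
\end{equation}
for an absolute constant $c_2>0$.

\paragraph{Sketches.}
The queried values are at most $1/2$, so an $\epsilon$-cut or $\epsilon$-spectral sketch has additive error at most $\epsilon/2<g/2$.
Lemma~\ref{lem:index} and~\eqref{eq:final} give the bound on its size.

\paragraph{Sparsifiers.}
Suppose that every member of the family has a vertex sparsifier of the relevant kind with at most $N$ vertices.
Then $N\ge k\ge1/\epsilon$.
At each query $S_\theta$, the value of the sparsifier is within $\epsilon/2$ of the true value, and so it is at most $1$.
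Lemma~\ref{lem:encode} therefore gives a data structure of $N^{O(1)}$ bits with additive error at most $7\epsilon<g/2$.
By Lemma~\ref{lem:index} and~\eqref{eq:final},
\[
 N^{O(1)}\ge(2\epsilon^qk)^{c_2/\epsilon^q}.
\]
Decreasing $c$ once more completes both proofs.\qed

\begin{remark}
An arrangement of $t$ hyperplanes in $\R^D$ has at most $(t+1)^D$ cells.
Here $t\le2^D$ and $D=O(\epsilon^{-2}\log k)$, so the graphs in Theorem~\ref{thm:cut} have $n$ vertices with $\log n=O(\epsilon^{-4}\log^2k)$.
The theorem thus also rules out cut vertex sparsifiers of size $f(\epsilon)\cdot\poly(k,\log n)$.
\end{remark}

\end{document}
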